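# From the Sausage Instability to Blow-up in Magnetic Relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Moffatt's magnetic relaxation equations with Darcy friction have solutions on $\mathbb R^3$ that start from smooth, compactly supported fields and develop an unbounded current in finite time. The magnetic field and the velocity remain bounded. The singularity is driven by the sausage instability of a toroidal field, which plays the role of the Rayleigh–Bénard instability in the Boussinesq system. We also show that, for a class of unstable Z-pinch equilibria, perturbations that are arbitrarily small in any Sobolev norm can produce such a singularity.

## 1. Introduction

A magnetic field frozen into an incompressible fluid can lower its energy without changing its topology. Arnold [2] and Moffatt [13] proposed using this process, called *magnetic relaxation*, to construct equilibria with prescribed topology. The proposal presupposes that the field stays regular at finite times, and two effects point in that direction. The first is *diffusion along field lines*: magnetic tension damps short waves that vary along the field. The second is *depletion in thin sheets*: a concentrated current sheet drives a flow that is almost a shear, and a shear parallel to a sheet does not steepen it.

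We show that an instability can defeat both effects. The idea comes from the work of Elgindi and Pasqualotto [8] on the Boussinesq system. There, a background that is stationary to leading order, but unstably stratified, amplifies the perturbations that in turn steepen the background. For magnetic relaxation the background will be a sheet of curved field lines, and their tension will take the place of gravity.

### 1.1 The magnetic relaxation equations

We study the system

$$\partial_tB+u\cdot\nabla B=B\cdot\nabla u,\qquad u=B\cdot\nabla B+\nabla P,\qquad \operatorname{div}u=\operatorname{div}B=0 \tag{1.1}$$

on $\mathbb R^3$; see Brenier [4] and Moffatt [14]. Smooth decaying solutions satisfy $\frac12\frac{d}{dt}\|B\|_{L^2}^2=-\|u\|_{L^2}^2$.

Beekie, Friedlander and Vicol [3] considered the family in which the second equation has $(-\Delta)^\gamma u$ on its left side. On $\mathbb T^d$ they proved local well-posedness in $H^\sigma$, $\sigma>d/2+1$, for all $\gamma\ge0$, and global well-posedness for $\gamma>d/2+1$. They asked whether singularities can form for smaller $\gamma$. We show that they do for the unregularized system, $\gamma=0$, in three-dimensional space.

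### 1.2 Statements of the main theorems

Write $r=(x_1^2+x_2^2)^{1/2}$ and $x^\perp=(-x_2,x_1,0)$. We call a field *toroidal* if it has the form $b\,x^\perp$ with $b$ smooth and axisymmetric. The solutions below are unique in the $H^\sigma$ class, $\sigma>5/2$, described in Section 2.

**Theorem 1.1.** *Let $\bar B_0\in C_c^\infty(\mathbb R^3)$ be a nonzero toroidal field. For every sufficiently small $T>0$, and all $\alpha\in(0,1)$ and $\eta>0$, there is a toroidal $B_0\in C_c^\infty(\mathbb R^3)$ with $\|B_0-\bar B_0\|_{C^\alpha}<\eta$ such that the solution of (1.1) with datum $B_0$ is smooth on $[0,T)\times\mathbb R^3$ and*

$$\lim_{t\to T}\|\operatorname{curl}B(t)\|_{L^\infty}=\infty. \tag{1.2}$$

*The velocity stays bounded, and the support of $B$ stays in a fixed ball. As $t\to T$, the field converges in $C^{\alpha'}$, for every $\alpha'<1$, to a field that is smooth outside one circle.*

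If $b_{\rm eq}$ depends only on $r$, then $B_{\rm eq}=b_{\rm eq}x^\perp$ is an equilibrium, known as a Z-pinch. It is linearly unstable to axisymmetric "sausage" modes wherever $b_{\rm eq}^2$ increases with $r$ [16]. Our second result turns this instability into a singularity.

**Theorem 1.2.** *Let $b_{\rm eq}$ be a function of $r$ that is smooth on $\mathbb R^3$ and constant for large $r$. Assume that $b_{\rm eq}^2$ is nondecreasing and not constant. For all $m\in\mathbb N$ and $\eta>0$, there is a toroidal $B_0$ with*

$$B_0-B_{\rm eq}\in H^\infty(\mathbb R^3),\qquad \|B_0-B_{\rm eq}\|_{H^m}<\eta,$$

*such that the solution of (1.1) with datum $B_0$ is smooth on a finite interval $[0,T)$ and satisfies (1.2).*

**Remark 1.3** (On the scope of the results). There is no force and no boundary, and the data are $C^\infty$. The proof uses rotational symmetry and $\gamma=0$. It does not cover $\mathbb T^3$, two dimensions, or $\gamma>0$.

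### 1.3 Remarks on previous works

#### 1.3.1 Magnetic relaxation

Brenier [4] constructed global dissipative solutions in two dimensions. The paper [3] contains three-dimensional solutions whose current grows without bound, but only as $t\to\infty$. Constantin and Pasqualotto [5] obtained equilibria by relaxing a Voigt regularization. Enciso and Peralta-Salas [9] found obstructions to topology-preserving relaxation toward a smooth equilibrium. To our knowledge, no finite-time singularity was known for (1.1).

#### 1.3.2 Singularities driven by instability

The solutions in [8] are asymptotically self-similar and of class $C^{1,\alpha}$. We take from that paper the role of the unstable background, but not its expansion in $\alpha$.

To reach smooth data we use a cascade of oscillatory layers. Córdoba and Martínez-Zoroa [6] introduced such a cascade for the forced incompressible porous media (IPM) equation; see also [1]. Following the unforced Euler construction [15], Zheng [17] and Dai [7] obtained unforced blow-up for the two-dimensional IPM equation.

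The closest work to ours is [17], and we borrow three devices from it:

- a slightly tilted layer rotates and amplifies the next one, with a gain that is exponential in the inverse tilt;
- an asymmetric periodic profile preserves a one-sided bound on the pressure Hessian;
- a displacement problem is solved from the terminal time.

Those theorems concern constant gravity in two flat dimensions and do not apply to (1.1). The proof below is self-contained. In place of a finite-order expansion followed by a correction, we solve an exact two-scale equation backward in time. We also allow the singular point to move, since no reflection fixes a circle $r=\text{const}>0$. Exact two-scale equations of this kind go back to nonlinear geometric optics [10], and the amplitude equation along rays is of the type studied in [12].

### 1.4 Broad description of the ideas

#### 1.4.1 Tension as gravity

For $B=b\,x^\perp$, the function $b$ is transported and the Lorentz force is $-b^2\nabla\Phi$ modulo a gradient, where $\Phi=r^2/2$. This structure is familiar from axisymmetric MHD [11]. Thus $b^2$ behaves like a density attracted to the axis. Axisymmetric perturbations are constant along field lines, so they escape the diffusion. A short wave with wave vector $k$ grows at the rate

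$$\lambda=2b\,\nabla b\cdot\Pi_k\nabla\Phi,\qquad \Pi_k=I-\frac{k\otimes k}{|k|^2}. \tag{1.3}$$

#### 1.4.2 An almost stationary, unstable background

Consider a sheet in which $\nabla b$ has size $G$ and makes a small angle $\theta$ with the radial direction. The sheet evolves at the slow rate $G\theta^2$, while transverse waves grow at the rate $G$. Its weak shear turns a transverse wave into a radial one, and the wave gains a factor $e^{c/\theta}$ along the way. This is enough to turn a perturbation that is tiny in $C^m$ into a steeper, less tilted sheet.

#### 1.4.3 From an approximate layer to an exact solution

We prescribe each new sheet at the final time and solve backward, so that the instability becomes damping. The oscillatory part of the layer then decays faster than any power of its wavelength. Its mean need not decay, but it is small and varies only on the much longer scales of the previous solution. Both parts are therefore negligible in $C^m$ at earlier times.

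### 1.5 Organization of the paper

Section 2 derives the reduced system. Section 3 proves backward stability of its linearization. Section 4 computes the amplification caused by a sheet. Section 5 adds one layer to an exact solution, and Section 6 iterates this step to prove the theorems.

We write $\mathbb P$ for the Leray projector, $(\nabla u)_{ij}=\partial_ju_i$, $H^\infty=\bigcap_mH^m$, and $e_1,e_2,e_3$ for the standard basis. The $C^m$ norm is the sum of the sup norms of the derivatives up to order $m$.

## 2. Derivation of the reduced system

### 2.1 Toroidal fields

Fix a function $b_{\rm eq}$ of $r$, possibly zero, that is smooth on $\mathbb R^3$ and constant for large $r$. Fix also $R>0$ and a smooth nondecreasing function $\Phi$ of $r$ that equals $r^2/2$ for $r\le R$ and is constant for large $r$. Until Section 6, constants $C$ depend only on $\Phi$ and $b_{\rm eq}$, and constants $C_m$ also depend on $m$.

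The reduced system is

$$\partial_tb+u\cdot\nabla b=0,\qquad u=-\mathbb P\big((b^2-b_{\rm eq}^2)\nabla\Phi\big). \tag{2.1}$$

By a *solution* of (2.1) we mean one with $b-b_{\rm eq}$ continuous in time with values in every $H^m$. The velocity law has order zero, so the usual energy method gives local existence and uniqueness in both time directions. In particular, axisymmetry is preserved.

A *strong solution* of (1.1) on $[0,T']$ is one for which, for some $\sigma>5/2$,

$$B-B_{\rm eq}\in C([0,T'];H^\sigma),\qquad \mathcal F:=B\cdot\nabla B-B_{\rm eq}\cdot\nabla B_{\rm eq}\in C([0,T'];H^{\sigma-1}),$$

and $u=\mathbb P\mathcal F$. Note that $B_{\rm eq}\cdot\nabla B_{\rm eq}$ is a gradient. When $B_{\rm eq}=0$, the condition on $\mathcal F$ is automatic.

**Lemma 2.1.** *Let $b$ be an axisymmetric solution of (2.1) on $[0,T']$ with $b=b_{\rm eq}$ for $r\ge R$. Then $B=b\,x^\perp$ is a strong solution of (1.1), and it is the only one with its initial datum.*

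*Proof.* Since $x^\perp\cdot\nabla b=0$, we have $\operatorname{div}B=0$ and $B\cdot\nabla B=-b^2(x_1,x_2,0)$. Hence $\mathcal F=-(b^2-b_{\rm eq}^2)\nabla\Phi$. The field $u$ commutes with rotations about the axis, that is, $u\cdot\nabla x^\perp=x^\perp\cdot\nabla u$. It follows that

$$\partial_tB+u\cdot\nabla B-B\cdot\nabla u=(\partial_tb+u\cdot\nabla b)\,x^\perp=0.$$

Let $(B',u')$ be another strong solution, and put $d=B'-B$ and $v=u'-u$. Then

$$\partial_td+u'\cdot\nabla d+v\cdot\nabla B=B'\cdot\nabla v+d\cdot\nabla u,\qquad v=\mathbb P(B'\cdot\nabla d+d\cdot\nabla B).$$

We test with $d$ and integrate by parts in the term $B'\cdot\nabla v$. A cutoff justifies this, because $|B'|\lesssim 1+|x|$ and $B'\cdot\nabla d\in L^2$. We obtain

$$\tfrac12\tfrac{d}{dt}\|d\|_{L^2}^2+\|v\|_{L^2}^2\le2\|\nabla B\|_{L^\infty}\|v\|_{L^2}\|d\|_{L^2}+\|\nabla u\|_{L^\infty}\|d\|_{L^2}^2.$$

Young's and Grönwall's inequalities give $d=0$. ∎

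### 2.2 A crude bound on higher derivatives

For a solution on $[0,T]$, let $X(t,x)$ be the flow of $u$ normalized by $X(T,x)=x$. Set

$$N_m[b]=2+\sup_{0\le t\le T}\big(\|b\|_{C^m}+\|u\|_{C^m}+\|\nabla X\|_{C^m}\big).$$

**Lemma 2.2.** *With $A=T\sup_t(1+\|b\|_{C^1}+\|u\|_{C^1})^2$, we have*

$$\log N_m[b]\le C_m\Big(A+\log\big(2+\|b(T)-b_{\rm eq}\|_{H^{m+3}}\big)\Big).$$

*Proof.* Put $d=b-b_{\rm eq}$. Then $\|u\|_{H^m}\le C_m(1+\|b\|_{L^\infty})\|d\|_{H^m}$, and the standard commutator estimate gives

$$\Big|\frac d{dt}\|d\|_{H^m}\Big|\le C_m(1+\|b\|_{C^1}+\|u\|_{C^1})^2\|d\|_{H^m}.$$

Grönwall's inequality and Sobolev embedding now bound $b$ and $u$. Differentiating the equation for the flow and inducting on $m$ gives

$$\|\nabla X\|_{C^m}\le\big(2+T\sup_t\|u\|_{C^{m+1}}\big)^{C_m}\exp\Big(C_m\int_0^T\|\nabla u\|_{L^\infty}dt\Big), \tag{2.2}$$

which completes the proof. ∎

## 3. Analysis of the linearized equation

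The bound of Lemma 2.2 is exponential in the gradients, which is too weak for adding a layer. We now show that a sign condition gives a polynomial bound backward in time. For $\xi\in\mathbb R^3$, define

$$Q_b(\xi)=\xi\cdot(\nabla u)\xi+2b\,(\xi\cdot\nabla b)(\xi\cdot\nabla\Phi),$$

and set

$$h_b(t)=\sup_{x,\ |\xi|=1}\max\{0,-Q_b(\xi)\},\qquad I[b]=\int_0^Th_b\,dt.$$

A *ray* is a particle trajectory together with a nonzero solution $k(t)$ of $\dot k=-(\nabla u)^Tk$ along it. On a ray, $\lambda$ is given by (1.3).

**Lemma 3.1** (Backward stability). *Let $b$ be a solution on $[t_1,T]\subset[0,T]$ with $\int_{t_1}^Th_b\,dt\le3$. Put*

$$S=1+2e^3\,T\sup|b|\,\sup|\nabla b|\,\sup|\nabla\Phi|.$$

*(i) If $w$ and $\mathfrak f$ are continuous in time with values in $H^\infty$, and*

$$\partial_tw+u\cdot\nabla w+v\cdot\nabla b=\mathfrak f,\qquad v=-\mathbb P(2bw\nabla\Phi), \tag{3.1}$$

*then $\|w(t)\|_{L^2}\le S\big(\|w(T)\|_{L^2}+\int_t^T\|\mathfrak f\|_{L^2}\big)$ for $t_1\le t\le T$.*

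*(ii) On every ray, $\exp\big(-\int_t^s\lambda\big)\le S$ for $t_1\le t\le s\le T$.*

*Proof.* Write $D_t=\partial_t+u\cdot\nabla$. Define $\zeta$ and the displacement $\xi$ by

$$D_t\zeta=\mathfrak f,\quad\zeta(T)=w(T),\qquad D_t\xi=(\nabla u)\xi+v,\quad\xi(T)=0.$$

Then $D_t\operatorname{div}\xi=0$ and $D_t(\xi\cdot\nabla b)=v\cdot\nabla b$. Hence $\operatorname{div}\xi=0$ and $w=\zeta-\xi\cdot\nabla b$. Since $\xi$ is divergence free, $\int\xi\cdot v=-\int2bw\,\xi\cdot\nabla\Phi$. Therefore

$$\frac12\frac d{dt}\|\xi\|_{L^2}^2=\int Q_b(\xi)-\int2b\zeta\,\xi\cdot\nabla\Phi\ge-h_b\|\xi\|_{L^2}^2-2\|b\nabla\Phi\|_{L^\infty}\|\zeta\|_{L^2}\|\xi\|_{L^2}.$$

Integrating backward gives

$$\|\xi(t)\|_{L^2}\le2e^3T\sup|b\nabla\Phi|\,\sup_{[t,T]}\|\zeta\|_{L^2}.$$

Also $\sup_{[t,T]}\|\zeta\|_{L^2}\le\|w(T)\|_{L^2}+\int_t^T\|\mathfrak f\|_{L^2}$. This proves (i).

For (ii), let $w(t)=\exp(-\int_t^s\lambda)$ and $v=-2bw\,\Pi_k\nabla\Phi$, so that $\dot w+v\cdot\nabla b=0$. Along the ray, solve $\dot\xi=(\nabla u)\xi+v$ with $\xi(s)=0$. Then $\xi\cdot k=0$ and $w=1-\xi\cdot\nabla b$. In particular $\xi\cdot v=-2bw\,\xi\cdot\nabla\Phi$. The preceding computation now applies pointwise, with $\zeta=1$. ∎

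## 4. Analysis of the amplitude equation near a sheet

From now on $R>1$, so that $\Phi(e_1)=\frac12$ and $\nabla\Phi(e_1)=e_1$. The singularity will form on the circle $\mathcal C=\{r=1,\ x_3=0\}$. To a small number $\theta>0$ we associate

$$\Lambda=\log\frac1\theta,\quad\varepsilon=e^{-\Lambda^2},\quad G=\theta^{-12},\quad\tau=(1+\theta^2)\theta^{10},\quad\nu=(1,0,\theta). \tag{4.1}$$

As $\theta\to0$, the number $\varepsilon$ is smaller than every power of $\theta$. The *central ray of tilt $\theta$* is the ray along $X(t,e_1)$ with $k(T)=\nu$.

**Definition 4.1.** A solution on $[0,T]$, with $T\ge\tau$, *carries a $\theta$-sheet* if $b(T,e_1)=\frac12$ and, at the points $X(t,e_1)$ with $T-\tau\le t\le T$,

$$|\nabla b-G\nu|+|\nabla u+G\,(\Pi_\nu e_1)\otimes\nu|\le\theta^{-4},\qquad|\nabla\Phi-e_1|\le\theta^8.$$

**Lemma 4.2** (Amplification). *Let $\theta$ be sufficiently small and let $b$ carry a $\theta$-sheet. Put $\theta'=\exp(-\theta^{-1/4})$ and $t_0=T-(1-\theta)\tau$. On the central ray of tilt $\theta'$,*

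$$k\cdot\nabla\Phi\ge\theta'\quad\text{on }[t_0,T],\qquad\int_{t_0}^T\lambda\,dt\ge\Big(\log\frac1{\theta'}\Big)^3.$$

*Proof.* Use the variable $s=(T-t)/\tau\in[0,1-\theta]$. Since $\tau G\,\Pi_\nu e_1=(1,0,-1/\theta)$, the ray equation becomes

$$\frac{dk}{ds}=Mk+O(\theta^6|k|),\qquad Mk=-\Big(k_1-\frac{k_3}\theta\Big)\nu.$$

We have $M\nu=0$ and $Me_1=-\nu$. Thus $e^{sM}=I+sM$, which has norm $O(1/\theta)$. Since $\theta'\le\theta^6$, Duhamel's formula gives

$$k=\bar k+O(\theta^5),\qquad\bar k=(1-s,\,0,\,-\theta s).$$

It follows that $k\cdot\nabla\Phi\ge1-s-C\theta^5\ge\theta/2\ge\theta'$.

Next, $|\bar k|\ge\theta$, so $\Pi_k=\Pi_{\bar k}+O(\theta^4)$. The vector $(\theta s,0,1-s)$ is orthogonal to $\bar k$, and a direct computation gives $\nu\cdot\Pi_{\bar k}e_1=\theta^2s/|\bar k|^2$. Since $2b=1$ on the ray,

$$\tau\lambda=\frac{(1+\theta^2)\,s}{(1-s)^2+\theta^2s^2}+O(\theta^2).$$

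The denominator is at most $2(1-s)^2$. Therefore

$$\int_{t_0}^T\lambda\,dt\ge\int_{1/2}^{1-\theta}\frac{ds}{4(1-s)^2}-1=\frac1{4\theta}-\frac32\ge\theta^{-3/4}.\qquad∎$$

## 5. Adding a layer to an exact solution

In this section $\mathsf P_m$ denotes a quantity of the form $(N_{m'}[b]/\theta)^{C_m}$, where the integer $m'$ depends only on $m$. It may change from line to line.

**Proposition 5.1.** *There are $m_1\in\mathbb N$ and $\theta_*>0$ with the following property. Let $\theta\le\theta_*$, and let $b$ be an axisymmetric solution on $[0,T]$ such that:*

- **(H1)** $\tau\le T\le\theta^{-3}$, $\ N_{m_1}[b]\le\theta^{-1}$, *and* $b(T,e_1)=\frac12$.
- **(H2)** $I[b]\le2$.
- **(H3)** *For some $t_0\in[0,T]$, the central ray of tilt $\theta$ satisfies $k\cdot\nabla\Phi\ge\theta$ on $[t_0,T]$. If $t_0>0$, it also satisfies*

$$\int_{t_0}^T\lambda\,dt\ge\Lambda^3. \tag{5.1}$$

*Then there is an axisymmetric solution $b^+$ on $[0,T]$, with velocity $u^+$ and flow $X^+$, such that:*

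- **(a)** $b^+$ *carries a $\theta$-sheet, and* $I[b^+]\le I[b]+\theta$.
- **(b)** *On $[0,T]\times\mathbb R^3$ we have $|b^+-b|+|u^+-u|+|X^+-X|\le\varepsilon\theta^{-C}$. Moreover $\sup_t(\|b^+\|_{C^1}+\|u^+\|_{C^1})\le\theta^{-C}$.*
- **(c)** $N_m[b^+]\le\varepsilon^{-C_m}\mathsf P_m$ *for every $m$.*
- **(d)** *If (5.1) holds, then $\|(b^+-b)(t)\|_{H^m}\le\mathsf P_m(\varepsilon^2+\varepsilon^{\Lambda-m})$ for every $m$ and $0\le t\le t_0$.*
- **(e)** *The function $(b^+-b)(T)$ is supported within distance $\theta$ of $\mathcal C$ and has $H^m$ norm at most $\varepsilon^{-C_m}$. It equals $G(\Phi-\frac12+\theta x_3)$ for $|x-e_1|\le\varepsilon^{3/2}$.*

The proof occupies the rest of this section. We take $m_1$ so large that $m'\le m_1$ in each of the finitely many occurrences of $\mathsf P_m$ with $m\le6$ in Sections 5.1–5.5. By (H1), those quantities are at most $\theta^{-C}$. We take $\theta_*$ so small that any fixed power of $\varepsilon$ used below absorbs these factors. No smallness is assumed at higher orders.

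### 5.1 The two-scale system

Define

$$\phi(x)=\Phi(x)-\tfrac12+\theta x_3,\qquad\Psi(x)=(x_1,x_2,\phi(x)),\qquad Y(t,y)=X(t,\Psi^{-1}(y)).$$

The map $\Psi$ is a diffeomorphism of $\mathbb R^3$ that fixes $e_1$ and commutes with rotations about the axis. Set

$$F=\nabla_yY,\quad g=F^TF,\quad k=F^{-T}e_3,\quad\beta(y)=b(t,Y(t,y)),\quad\Gamma=F^T\nabla\Phi.$$

Here and below, Eulerian quantities such as $\nabla\Phi$ are evaluated at $Y(t,y)$. The function $\beta$ does not depend on $t$, and $\det F=1/\theta$. For each $y$, the pair $(Y,k)$ is a ray, and $y=e_1$ gives the central ray of tilt $\theta$. Let $\lambda(t,y)$ be the corresponding rate (1.3). The $C^m$ norms of $F$, $F^{-1}$, $\beta$, $\Gamma$, $k$, $|k|^{-1}$ and $\lambda$ are at most $\mathsf P_m$.

We introduce a fast variable $z\in\mathbb T=\mathbb R/2\pi\mathbb Z$ and write $\|\cdot\|_m$ for the norm of $H^m(\mathbb R^3\times\mathbb T)$. Let $\langle A\rangle$ be the mean of $A$ in $z$, and let $A^*=A-\langle A\rangle$. Put

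$$D=\varepsilon\nabla_y+e_3\partial_z.$$

Let $\mathcal H$ be the closed space of $L^2$ vector fields $V$ with $D\cdot V=0$. For $\Theta\in L^2$, the Lax–Milgram lemma gives a unique $\mathcal P\Theta\in\mathcal H$ such that $g\,\mathcal P\Theta+\Theta$ is orthogonal to $\mathcal H$. The operator $\mathcal P$ commutes with $\langle\cdot\rangle$, and its $L^2$ norm is at most $\|g^{-1}\|_{L^\infty}$.

Since $\mathcal H$ is translation invariant, difference quotients give, for derivatives $\partial^\mu$ in $(y,z)$,

$$\partial^\mu\mathcal P\Theta=\mathcal P\big(\partial^\mu\Theta+[\partial^\mu,g]\mathcal P\Theta\big),\qquad\|\mathcal P\Theta\|_m\le\mathsf P_m\|\Theta\|_m. \tag{5.2}$$

These bounds involve no negative power of $\varepsilon$. Testing against fields $D\times A$ shows also that

$$D\times(g\,\mathcal P\Theta+\Theta)=0. \tag{5.3}$$

For $z_0\in\mathbb T$, define the *slice* of a function $A(t,y,z)$ by

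$$A^\flat(t,Y(t,y))=A(t,y,y_3/\varepsilon+z_0).$$

Then

$$(\partial_t+u\cdot\nabla)A^\flat=(\partial_tA)^\flat,\quad\varepsilon\nabla A^\flat=(F^{-T}DA)^\flat,\quad\int_{\mathbb T}\|A^\flat\|_{L^2}^2\,dz_0=\theta^{-1}\|A\|_0^2. \tag{5.4}$$

Sobolev embedding in $z$ also gives $\|A^\flat\|_{H^m}\le\varepsilon^{-m}\mathsf P_m\|A\|_{m+1}$.

Let $\varrho\in H^\infty$ and $V=\mathcal P(\varrho\Gamma)$. Because $\det F$ is constant, $(FV)^\flat$ is divergence free. By (5.3), the field $(FV)^\flat+\varrho^\flat\nabla\Phi$ is curl free. Both lie in $L^2$, so

$$(F\,\mathcal P(\varrho\Gamma))^\flat=-\mathbb P(\varrho^\flat\nabla\Phi). \tag{5.5}$$

We will solve

$$\partial_tW+V\cdot(\nabla_y\beta+DW)=0,\qquad V=\mathcal P(\varrho\Gamma),\qquad\varrho=2\beta W+\varepsilon W^2. \tag{5.6}$$

By (5.4) and (5.5), for every $z_0$ the pair

$$b^+=b+\varepsilon W^\flat,\qquad u^+=u+\varepsilon(FV)^\flat \tag{5.7}$$

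is then an exact solution of (2.1). The solution in the proposition will be the one with $z_0=0$.

Note that $V\cdot D=\mathcal U\cdot\nabla_{y,z}$, where $\mathcal U=(\varepsilon V,V_3)$. In view of (5.2), equation (5.6) is a transport equation with a velocity law of order zero. The energy method solves it locally in $H^\infty$, backward from $t=T$, and the solution continues as long as $\|W\|_6$ stays bounded.

### 5.2 The principal part and the terminal datum

Let $\Xi=gV+\varrho\Gamma$. The identities $D\cdot V=0$ and (5.3) give

$$V_3^*=-\varepsilon\,\partial_z^{-1}\operatorname{div}_yV^*,\qquad\Xi_i^*=\varepsilon\,\partial_z^{-1}\big(\partial_{y_i}\Xi_3^*-\partial_{y_3}\Xi_i^*\big),\quad i=1,2. \tag{5.8}$$

On the other hand, $k\cdot FV=V_3$ and $FV+\varrho\nabla\Phi=F^{-T}\Xi$. Splitting $FV^*$ along $k$ and $k^\perp$, we find

$$FV^*=-\varrho^*\,\Pi_k\nabla\Phi+\frac{k}{|k|^2}V_3^*+\sum_{i=1,2}\Xi_i^*\,\Pi_kF^{-T}e_i.$$

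Consequently

$$V^*=-2\beta W^*\,F^{-1}\Pi_k\nabla\Phi+\varepsilon\mathcal R. \tag{5.9}$$

Here $\mathcal R$ is a finite sum of terms $c(t,y)\,\partial_z^{-i}\partial_y^\mu A^*$ with $0\le i\le 1$, $|\mu|\le1$ and $\|c\|_{C^m}\le\mathsf P_m$, where $A$ is $W$, $W^2$, or a component of $V$. The third component of the leading term in (5.9) vanishes. Its scalar product with $\nabla_y\beta$ is $-\lambda W^*$.

Set $E(t,s,y)=\exp(-\int_t^s\lambda(t',y)\,dt')$. By Lemma 3.1(ii), for $t\le s$,

$$E(t,s,y)\le S\le\theta^{-C},\qquad|\partial_y^\mu E|\le\mathsf P_{|\mu|}\,E. \tag{5.10}$$

Fix an even function $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$.

*The envelope.* Choose $C_0\ge1$ such that

$$|\nabla_y\beta|+|\nabla_y(k\cdot\nabla\Phi)|+\int_0^T|\nabla_y\lambda|\,dt\le\theta^{-C_0}.$$

Let $\ell=\theta^{C_0+2}$ and $y'=(y_1,y_2)$, and define

$$\Omega=\big\{\,\big||y'|-1\big|\le\ell,\ |y_3|\le\ell\,\big\},\qquad a(t,y)=G\,\chi\Big(\frac{|y'|-1}\ell\Big)\chi\Big(\frac{y_3}\ell\Big)E(t,T,y).$$

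By axisymmetry and (H3), on $\Omega$ we have

$$\beta>0,\qquad k\cdot\nabla\Phi>0\quad\text{for }t\ge t_0. \tag{5.11}$$

If (5.1) holds, then on $\Omega$ we also have

$$E(t,T,y)\le Se^{1-\Lambda^3}=eS\varepsilon^\Lambda\quad\text{for }t\le t_0. \tag{5.12}$$

*The profile.* Choose $C_1\ge1$ such that $2T|\beta|\,a\,|k||\nabla\Phi|\le\theta^{-C_1}$, and let $\delta=\theta^{C_1+2}$. Define $f$ on $\mathbb T$ by $f(0)=0$ and

$$f'(z)=\frac{\chi(z/\delta)-c\delta}{1-c\delta}\quad\text{for }|z|\le\pi,\qquad c=\frac1{2\pi}\int\chi.$$

Then $f$ is smooth, periodic and odd. It satisfies $-\delta\le f'\le1$, and $f(z)=z$ for $|z|\le\delta/2$.

Put $W^0=a(t,y)f(z)$. Then

$$\langle W^0\rangle=0,\qquad\partial_tW^0=\lambda W^0,\qquad\|W^0\|_m\le\mathsf P_m.$$

We solve (5.6) with $W(T)=W^0(T)$. For $z_0=0$, this gives

$$(b^+-b)(T)=\varepsilon\,a(T,\Psi(x))\,f(\phi(x)/\varepsilon).$$

This function is axisymmetric and has the properties listed in (e).

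### 5.3 The bootstrap assumption and the sign condition

Suppose that the solution exists on $[t_1,T]$ and satisfies there

$$\|W-W^0\|_6\le\varepsilon^{1/2}. \tag{5.13}$$

Then $\|W\|_6+\|V\|_6+\|\mathcal R\|_5\le\theta^{-C}$. Since $\langle V\rangle=\mathcal P(\langle\varrho\rangle\Gamma)$, we also have $\|\langle V\rangle\|_6\le\varepsilon^{1/2}\theta^{-C}$. We use (5.9) and the embedding $H^5(\mathbb R^3\times\mathbb T)\subset C^2$ to obtain

$$\|FV+2\beta af\,\Pi_k\nabla\Phi\|_{C^2}\le\varepsilon^{1/2}\theta^{-C},\qquad\|\mathcal U\|_{C^2}\le\varepsilon^{1/3}. \tag{5.14}$$

Hence, on every slice, $|b^+-b|+|u^+-u|\le\varepsilon\theta^{-C}$ and

$$\begin{aligned}\nabla(b^+-b)&=af'\,k+O(\varepsilon^{1/3}),\\ \nabla(u^+-u)&=-2\beta af'\,(\Pi_k\nabla\Phi)\otimes k+O(\varepsilon^{1/3}).\end{aligned} \tag{5.15}$$

In particular $\|b^+\|_{C^1}+\|u^+\|_{C^1}\le\theta^{-C}$.

Inserting (5.15) into the definition of $Q$ gives

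$$Q_{b^+}(\xi)-Q_b(\xi)=2\beta af'\,\frac{(k\cdot\xi)^2\,(k\cdot\nabla\Phi)}{|k|^2}+O(\varepsilon^{1/4})|\xi|^2.$$

For $t\ge t_0$, the first term is at least $-\theta^2T^{-1}|\xi|^2$. This follows from (5.11), the bound $f'\ge-\delta$, and the choice of $\delta$. For $t<t_0$, (5.12) shows that the first term is $O(\varepsilon)|\xi|^2$. Thus, for every $z_0$,

$$\int_{t_1}^Th_{b^+}\,dt\le I[b]+\theta^2+CT\varepsilon^{1/4}\le I[b]+\theta\le3. \tag{5.16}$$

So Lemma 3.1 applies to every slice $b^+$, with a constant that is at most $\theta^{-C}$.

### 5.4 Estimates at high order

We claim that, on $[t_1,T]$,

$$\|W\|_m+\|V\|_m\le\mathsf P_m\quad\text{for all }m. \tag{5.17}$$

This is known for $m\le6$. Let $m\ge7$ and assume it for $m-1$. For $|\mu|=m$, put

$$w=\partial^\mu W,\qquad v=\mathcal P\big(2(\beta+\varepsilon W)\,w\,\Gamma\big).$$

By (5.2) and the Leibniz rule, $\partial^\mu V-v$ is $\mathcal P$ applied to terms that contain at most $m-1$ derivatives of $W$ or $V$. Hence $\|\partial^\mu V-v\|_0\le\mathsf P_m$.

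Differentiating (5.6), we obtain

$$\partial_tw+V\cdot Dw+v\cdot(\nabla_y\beta+DW)=\mathfrak f, \tag{5.18}$$

where

$$\begin{aligned}\mathfrak f={}&(v-\partial^\mu V)\cdot(\nabla_y\beta+DW)-\sum_{0<\mu'\le\mu}\binom\mu{\mu'}\partial^{\mu-\mu'}V\cdot\nabla_y\partial^{\mu'}\beta\\&-\sum_{0<\mu'<\mu}\binom\mu{\mu'}\partial^{\mu'}\mathcal U\cdot\nabla_{y,z}\partial^{\mu-\mu'}W.\end{aligned}$$

The first line is bounded in $L^2$ by $\mathsf P_m$. In the last sum, the terms with $|\mu'|=1$ are bounded by $C_m\varepsilon^{1/3}\|W\|_m$, by (5.14).

In the remaining terms, the two factors are bounded by $\mathsf P_m$ in $H^{m-1-|\mu'|}$ and $H^{|\mu'|-2}$ respectively. These indices are nonnegative and add up to $m-3>2$. Since the dimension is four, the product is bounded by $\mathsf P_m$ in $L^2$. Altogether,

$$\|\mathfrak f\|_0\le\mathsf P_m+C_m\varepsilon^{1/3}\|W\|_m.$$

By (5.4) and (5.5), each slice of (5.18) is exactly equation (3.1) for the solution $b^+$. We apply Lemma 3.1(i), take the $L^2$ norm in $z_0$, and sum over $\mu$. This gives

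$$\|W(t)\|_m\le\mathsf P_m+C_m\theta^{-C}\varepsilon^{1/3}\int_t^T\|W\|_m\,dt'.$$

The exponent $C$ does not depend on $m$, and $T\theta^{-C}\varepsilon^{1/3}\le1$. Grönwall's inequality therefore costs only a factor $e^{C_m}$. Together with (5.2), this proves (5.17).

### 5.5 The mean and the oscillatory part

Since $D\cdot V=0$, we have $\langle V\cdot DW\rangle=\varepsilon\operatorname{div}_y\langle VW\rangle$. Averaging (5.6) in $z$ gives

$$\partial_t\langle W\rangle+\mathcal P(2\beta\langle W\rangle\Gamma)\cdot\nabla_y\beta=-\varepsilon\operatorname{div}_y\langle VW\rangle-\varepsilon\,\mathcal P(\langle W^2\rangle\Gamma)\cdot\nabla_y\beta,$$

with $\langle W\rangle(T)=0$. This is equation (3.1) for $b$, written in the coordinates $y$. By (5.17), its right side is at most $\varepsilon\mathsf P_m$ in $H^m$.

A derivative of order $m\ge1$ of $\langle W\rangle$ solves an equation of the same form. By (5.2), the additional source is at most $\mathsf P_m\|\langle W\rangle\|_{m-1}$ in $L^2$. Lemma 3.1(i) and induction on $m$ give

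$$\|\langle W\rangle\|_m+\|\langle V\rangle\|_m\le\varepsilon\mathsf P_m. \tag{5.19}$$

Combining this with (5.8), we get $\|\varepsilon^{-1}V_3\|_{C^m}\le\mathsf P_m$.

By (5.9), the oscillatory part satisfies $\partial_tW^*=\lambda W^*+\varepsilon\mathcal E$, where

$$\mathcal E=-\mathcal R\cdot\nabla_y\beta-\big(V\cdot\nabla_yW+\varepsilon^{-1}V_3\,\partial_zW^*\big)^*.$$

Therefore

$$W^*(t)=W^0(t)-\varepsilon\int_t^TE(t,s,y)\,\mathcal E(s)\,ds. \tag{5.20}$$

We have $\|\mathcal E\|_m\le\mathsf P_m$. So (5.10), (5.19) and (5.20) give

$$\|W-W^0\|_6\le\varepsilon\theta^{-C}\le\tfrac12\varepsilon^{1/2}.$$

This improves (5.13). By continuity, $W$ exists on $[0,T]$, and all the preceding estimates hold there.

### 5.6 Decay of the oscillatory part

We now prove (d). For integers $j\ge0$, define

$$\omega_j(t,y)=\varepsilon^j+\mathbf 1_\Omega(y)E(t,T,y),\qquad\|A\|_{m,j}=\sup_t\sum_{|\mu|\le m}\|\omega_j^{-1}\partial^\mu A(t)\|_0.$$

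The weights do not depend on $z$ and are never differentiated. By (5.10), for $t\le s$,

$$\varepsilon\omega_j\le\omega_{j+1},\qquad E(t,s,y)\,\omega_j(s,y)\le S\,\omega_j(t,y). \tag{5.21}$$

Also $\|W^0\|_{m,j}\le\mathsf P_m$ for every $j$.

For any two functions, $(AB)^*=(A^*B)^*+\langle A\rangle B^*$. Hence every term of $\mathcal R$ and $\mathcal E$ contains a factor that is $W^*$ or $V^*$, with at most one derivative. We bound the other factor in $C^m$, using (5.17) and the bound on $\varepsilon^{-1}V_3$. This yields

$$\|\mathcal R\|_{m,j}+\|\mathcal E\|_{m,j}\le\mathsf P_m\big(\|W^*\|_{m+1,j}+\|V^*\|_{m+1,j}\big).$$

Next we differentiate (5.20) and (5.9), and use (5.10) and (5.21). We obtain

$$\|W^*\|_{m,j+1}+\|V^*\|_{m,j+1}\le\mathsf P_m\big(1+\|W^*\|_{m+1,j}+\|V^*\|_{m+1,j}\big).$$

The norms with $j=0$ are controlled by (5.17). After $m+1$ iterations we have $\|W^*\|_{m+1,m+1}\le\mathsf P_m$.

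If (5.1) holds and $t\le t_0$, then (5.12) implies

$$\|W^*(t)\|_{m+1}\le\mathsf P_m(\varepsilon^{m+1}+\varepsilon^\Lambda).$$

Passing to the slice costs $\varepsilon^{-m}\mathsf P_m$ for $W^*$. It costs only $\mathsf P_m$ for $\langle W\rangle$, which does not depend on $z$. Thus (5.7) and (5.19) give (d).

### 5.7 The new flow and the new sheet

Take $z_0=0$. The solution $b^+$ is axisymmetric because its terminal datum is. Let $Z=(Z_y,Z_z)$ be the flow of $\mathcal U$ on $\mathbb R^3\times\mathbb T$, with $Z(T)=\mathrm{id}$. This flow preserves $z-y_3/\varepsilon$, so

$$X^+(t,x)=Y\big(t,\,Z_y(t,\Psi(x),\phi(x)/\varepsilon)\big).$$

It follows that $|X^+-X|\le T\varepsilon\sup|F|\sup|V|\le\varepsilon\theta^{-C}$. With Section 5.3, this proves (b).

By (5.14), $\int_0^T\|\nabla\mathcal U\|_{L^\infty}dt\le1$. Applying (2.2) to $\mathcal U$ and using (5.17), we get $\|\nabla Z\|_{C^m}\le\mathsf P_m$. The chain rule and (5.7) now give (c).

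It remains to prove (a). The bound on $I[b^+]$ is (5.16), and $b^+(T,e_1)=\frac12$ by (e).

By (5.14), the point $Z(t,e_1,0)$ stays within $\varepsilon^{1/4}$ of $(e_1,0)$. Along $X^+(t,e_1)$ we therefore have $f'=1$. The quantities $a$, $k$, $\beta$ and $\nabla\Phi$ differ there from their values at $y=e_1$ by $O(\varepsilon^{1/5})$.

At $y=e_1$ we have $2\beta=1$, and (H1) gives $|\lambda|+|u|+|\nabla u|+|\nabla b|\le C\theta^{-1}$. Since $\tau\le2\theta^{10}$, for $T-\tau\le t\le T$ we find

$$a=G(1+O(\theta^9)),\qquad k=\nu+O(\theta^9),\qquad\nabla\Phi=e_1+O(\theta^9).$$

Inserting this into (5.15), we see that along $X^+(t,e_1)$,

$$\nabla b^+=G\nu+O(\theta^{-3}),\qquad\nabla u^+=-G(\Pi_\nu e_1)\otimes\nu+O(\theta^{-3}).$$

Hence $b^+$ carries a $\theta$-sheet, and Proposition 5.1 is proved. ∎

## 6. Proofs of Theorems 1.1 and 1.2

System (2.1) is invariant under vertical translations and under the scaling

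$$b\mapsto\kappa_1\,b(\kappa_1^2t,\kappa_2x),\qquad\Phi\mapsto\kappa_2^{-2}\Phi(\kappa_2x),\qquad\kappa_1\ne0,\ \kappa_2>0,$$

with $b_{\rm eq}$ scaled like $b$. The quantity $I[b]$ is unchanged by these transformations.

### 6.1 The initial solution

*For Theorem 1.1*, let $b_{\rm eq}=0$ and $\bar B_0=\bar b_0x^\perp$. Choose $R$ with $\operatorname{supp}\bar b_0\subset\{r<R\}$, and let $b^{(0)}$ solve (2.1) with datum $\bar b_0$. Fix a point off the axis at which $\bar b_0\ne0$, and follow its trajectory. Write $e_r=\nabla r$. For every sufficiently small $T$:

- $I[b^{(0)}]\le1$;
- the support of $b^{(0)}$ stays in a compact subset of $\{r<R\}$;
- every ray on this trajectory with $k(T)=e_r+\theta e_3$, $|\theta|\le1$, satisfies $k\cdot\nabla\Phi\ge c>0$ on $[0,T]$.

Fix such a $T$. Using the symmetries, we may assume that the trajectory ends at $e_1$ and that $b^{(0)}(T,e_1)=\frac12$. For every small $\theta_1$, hypotheses (H1)–(H3) hold with $\theta=\theta_1$ and $t_0=0$.

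*For Theorem 1.2*, choose a radius at which $(b_{\rm eq}^2)'>0$. After scaling, this radius is $1$, with $b_{\rm eq}(1)=\frac12$ and $b_{\rm eq}'(1)>0$. Choose $R>2$ such that $b_{\rm eq}$ is constant for $r\ge R-1$. Let

$$b^{(0)}=b_{\rm eq},\qquad T=\theta_1^{-3}.$$

Here $u=0$ and $Q_{b^{(0)}}(\xi)=(b_{\rm eq}^2)'\,\Phi'\,(\xi\cdot e_r)^2\ge0$. Thus $I[b^{(0)}]=0$. On the central ray of tilt $\theta_1$,

$$k\cdot\nabla\Phi=1,\qquad\lambda=b_{\rm eq}'(1)\,\frac{\theta_1^2}{1+\theta_1^2}.$$

For small $\theta_1$, hypotheses (H1)–(H3) hold with $t_0=0$, and so does (5.1).

In both cases $N_m[b^{(0)}]$ is bounded independently of $\theta_1$. From now on, constants may depend on these bounds, but not on $n$ or $\theta_1$.

### 6.2 The iteration

Define $\theta_{n+1}=\exp(-\theta_n^{-1/4})$, and let $\Lambda_n,\varepsilon_n,G_n,\tau_n$ be as in (4.1). Then $\Lambda_{n+1}=e^{\Lambda_n/4}$. We obtain $b^{(n)}$ from $b^{(n-1)}$ by applying Proposition 5.1 with $\theta=\theta_n$.

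Suppose that this has been done up to some $n\ge1$. We claim that

$$\log N_m[b^{(n)}]\le C_m\Lambda_n^C\quad\text{for all }m. \tag{6.1}$$

If $n\ge2$, apply Lemma 2.2 to $b^{(n-1)}$. By (b) and $T\le\theta_{n-1}^{-3}$, we have $A\le\theta_{n-1}^{-C}=\Lambda_n^{4C}$. By (e),

$$\log\big(2+\|b^{(n-1)}(T)-b_{\rm eq}\|_{H^{m+3}}\big)\le C_m\Lambda_{n-1}^2.$$

Hence $\log N_m[b^{(n-1)}]\le C_m\Lambda_n^C$ for all $m$. This bound also holds for $n=1$. Substituting it into (c) proves (6.1).

Since $\Lambda_{n+1}$ is exponential in $\Lambda_n$, it follows that

$$N_m[b^{(n)}]\le\theta_{n+1}^{-1}\quad\text{whenever }\Lambda_n\text{ exceeds a threshold depending only on }m. \tag{6.2}$$

Take $\theta_1$ so small that this applies to $m=m_1$ for all $n$, and so that $\sum_n\theta_n\le1$. Then $b^{(n)}$ satisfies (H1) with $\theta=\theta_{n+1}$. It satisfies (H2) by (a). Finally, it carries a $\theta_n$-sheet, so Lemma 4.2 gives (H3) and (5.1) with $t_0\ge T-\tau_n$. The iteration therefore continues indefinitely.

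### 6.3 Passage to the limit

Fix $m$. By (6.2), at step $n$ we have $\mathsf P_m\le\theta_n^{-C_m}$ for all large $n$. Then (d) gives

$$\sup_{0\le t\le T-\tau_{n-1}}\|b^{(n)}-b^{(n-1)}\|_{H^m}\le\varepsilon_n. \tag{6.3}$$

Since $\tau_n\to0$, the sequence $b^{(n)}-b_{\rm eq}$ converges in $C([0,T'];H^m)$ for every $T'<T$ and every $m$. The limit $b$ is a smooth axisymmetric solution of (2.1) on $[0,T)$.

By (b) and interpolation, for $0<\alpha<1$,

$$\sup_{0\le t\le T}\|b^{(n)}-b^{(n-1)}\|_{C^\alpha}\le\varepsilon_n^{1-\alpha}\theta_n^{-C}. \tag{6.4}$$

Thus $b\in C([0,T];C^\alpha)$ for every $\alpha<1$. Property (b) also shows that $u$ is bounded. By (e), $b(T)$ is smooth outside $\mathcal C$.

The terminal datum is modified only within distance $\theta_1$ of $\mathcal C$. By (b), all the flows stay within $\sum_n\varepsilon_n^{1/2}$ of the flow of $b^{(0)}$. For small $\theta_1$ we conclude that $b=b_{\rm eq}$ for $r\ge R$. In the setting of Theorem 1.1, we also conclude that $b$ is supported in a fixed ball. By Lemma 2.1, $B=b\,x^\perp$ is the unique strong solution of (1.1) with datum $B_0=b(0)x^\perp$ on every $[0,T']$ with $T'<T$.

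In Theorem 1.1, summing (6.4) shows that $\|B_0-\bar B_0\|_{C^\alpha}\to0$ as $\theta_1\to0$.

In Theorem 1.2, fix $m$ and take $\theta_1$ small depending on $m$. Then (6.3) holds for every $n\ge2$. The same bound holds for $n=1$ at $t=0$, because (5.1) is available at the first step. Hence $\|B_0-B_{\rm eq}\|_{H^m}\le C_m\sum_n\varepsilon_n$, which is less than $\eta$ for small $\theta_1$.

### 6.4 Blow-up of the current

Let $p_n=(1+\varepsilon_n^{3/2})e_1$. We estimate $b(T,p_n)-b(T,e_1)$ in three parts:

- By (e), the $n$-th layer contributes at least $G_n\varepsilon_n^{3/2}$.
- By (H1), the solution $b^{(n-1)}$ contributes at most $C\theta_n^{-1}\varepsilon_n^{3/2}$ in absolute value.
- By (b), all later layers together contribute at most $\varepsilon_n^2$ in absolute value.

Therefore

$$\frac{b(T,p_n)-b(T,e_1)}{|p_n-e_1|}\ge\frac{G_n}2.$$

Since $b(t)\to b(T)$ uniformly, the mean value theorem gives

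$$\liminf_{t\to T}\ \sup_{[e_1,p_n]}\partial_rb(t)\ge\frac{G_n}2\quad\text{for every }n.$$

The axial component of $\operatorname{curl}B$ is $2b+r\partial_rb$, and $b$ is bounded. As $G_n\to\infty$, this proves (1.2). In particular, $B$ has no continuation to time $T$ as a strong solution. Theorems 1.1 and 1.2 follow. ∎

## 7. Some closing remarks

The magnetic energy of the solutions in Theorem 1.1 decreases up to the singular time, but it does not control the current. Any theory of (1.1) that covers all smooth three-dimensional data must therefore allow weak solutions, even on bounded time intervals.

Our fields have zero helicity, and their symmetry is what makes the backward problem well posed. It would be interesting to know whether the singularity survives the addition of a poloidal field, which restores diffusion along field lines. For $\gamma>0$, the first obstacle is to find a substitute for Lemma 3.1.

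## References

[1] L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Extending the Córdoba–Martínez-Zoroa IPM blow-up to uniformly space-time smooth forcing*, arXiv:2609.16470.

[2] V. I. Arnold, *The asymptotic Hopf invariant and its applications*, Selecta Math. Soviet. 5 (1986); Russian original 1974.

[3] R. Beekie, S. Friedlander, V. Vicol, *On Moffatt's magnetic relaxation equations*, Comm. Math. Phys. 390 (2022).

[4] Y. Brenier, *Topology-preserving diffusion of divergence-free vector fields and magnetic relaxation*, Comm. Math. Phys. 330 (2014).

[5] P. Constantin, F. Pasqualotto, *Magnetic relaxation of a Voigt–MHD system*, Comm. Math. Phys. 402 (2023).

[6] D. Córdoba, L. Martínez-Zoroa, *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, arXiv:2410.22920.

[7] M. Dai, *Finite-time blowup for 2D unforced IPM*, arXiv:2610.06712.

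[8] T. M. Elgindi, F. Pasqualotto, *From instability to singularity formation in incompressible fluids*, arXiv:2310.19780.

[9] A. Enciso, D. Peralta-Salas, *Obstructions to topological relaxation for generic magnetic fields*, Arch. Ration. Mech. Anal. 249 (2025).

[10] J.-L. Joly, G. Métivier, J. Rauch, *Coherent and focusing multidimensional nonlinear geometric optics*, Ann. Sci. École Norm. Sup. 28 (1995).

[11] Z. Lei, *On axially symmetric incompressible magnetohydrodynamics in three dimensions*, J. Differential Equations 259 (2015).

[12] A. Lifschitz, E. Hameiri, *Local stability conditions in fluid dynamics*, Phys. Fluids A 3 (1991).

[13] H. K. Moffatt, *Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part 1*, J. Fluid Mech. 159 (1985).

[14] H. K. Moffatt, *Some topological aspects of fluid dynamics*, J. Fluid Mech. 914 (2021).

[15] OpenAI, *Finite time blowup for the Euler equation*, preprint, 2026.

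[16] R. J. Tayler, *The adiabatic stability of stars containing magnetic fields. I. Toroidal fields*, Mon. Not. R. Astron. Soc. 161 (1973).

[17] F. Zheng, *Finite-time blowup of the IPM equation from smooth initial data without forcing*, arXiv:2610.06544.
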